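\documentclass[11pt,letterpaper]{amsart}
\usepackage[margin=0.9in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\e}{\varepsilon}
\newcommand{\pa}{\partial}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cT}{\mathcal{T}_0}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\sj}{\mathsf{j}}
\newcommand{\sv}{\mathsf{v}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\tG}{\widetilde{G}}
\newcommand{\ang}[1]{\langle #1\rangle}
\newcommand{\les}{\lesssim}
\newcommand{\lea}{\lessapprox}
\let\div\relax
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\div}{div}

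\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{defi}[theorem]{Definition}

\begin{document}

\title[Plasmas in a uniform magnetic field]{Global dispersion for the $3$d relativistic Vlasov--Maxwell system\\ in a uniform magnetic field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the relativistic Vlasov--Maxwell system in $\R^3$, with any number of species, near the state made of a uniform magnetic field and no particles. The initial distributions are small, compactly supported, Gevrey of index less than $2$, and vanish near the momenta parallel to the field. No symmetry or neutrality is assumed. We prove that the solution is global, that the densities and the self-generated field decay like $1/t$, and that the plasma spreads at most logarithmically across the field lines. The rescaled density of guiding centers approaches a solution of a two dimensional gyrokinetic system in logarithmic time.

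The forces are not integrable in time, and they act on a distribution whose momentum gradient grows linearly. We remove their oscillating part by normal forms for the transport equation. The resulting loss of derivatives is recovered from velocity averaging on the light cone and from the mixing of gyrophases.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A collisionless plasma with finitely many species, of masses $m_i>0$ and charges $q_i\neq0$, is described by the relativistic Vlasov--Maxwell system
\begin{subequations}\label{VM}
\begin{align}
&\pa_tf_i+\hat v\cdot\nabla_xf_i+q_i(E+\hat v\times B)\cdot\nabla_vf_i=0,\qquad \hat v=v/v^0,\quad v^0=(m_i^2+|v|^2)^{1/2},\\
&\pa_tE=\curl B-j,\qquad \pa_tB=-\curl E,\qquad \div E=\rho,\qquad \div B=0,\\
&J=(\rho,j)=\sum_iq_i\int_{\R^3}(1,\hat v)f_i\,dv,
\end{align}
\end{subequations}
where $x,v\in\R^3$. A uniform magnetic field without particles is a steady solution. After a rotation and a dilation it is $(f,E,B)=(0,0,e_3)$.

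Small perturbations of the zero solution are well understood. The particles move almost on straight lines and fill a volume of size $t^3$, and the force on them is $O(t^{-2})$. In a uniform magnetic field they move on helices, and can only escape in the direction $e_3$. One then expects densities and forces of size $1/t$, which are not integrable. The question is whether a small plasma still disperses, and what its asymptotic state is. We answer it for Gevrey distributions with a loss cone, that is, for distributions in which every particle gyrates.

We write $x=(x_\perp,x_3)$ and $v=(v_\perp,v_3)$. The following is a short form of Theorem \ref{mainprecise}.

\begin{theorem}\label{main}
Let the initial distributions be compactly supported in $\R^3\times\{v_\perp\neq0\}$. Let the initial field be the sum of $(0,e_3)$, the Coulomb field, and a compactly supported field. Assume that the perturbation has size $\e\ll1$ in a Gevrey class of index less than $2$. Then \eqref{VM} has a unique global smooth solution, and
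\[
\sum_i\int f_i(t,x,v)\,dv+|E(t,x)|+|B(t,x)-e_3|\leq \frac{C\e}{1+t}.
\]
On the support of the $f_i$ the momenta are bounded and $|x_\perp|\leq C+C\e\log(1+t)$. As $t\to\infty$, the rescaled densities of guiding centers approach, at a polynomial rate, a solution of the gyrokinetic system \eqref{GK} evaluated at the time $\log(t^2-x_3^2)^{1/2}$.
\end{theorem}

\subsection{Previous results}
We recall the work that is closest to ours.

\smallskip
{\it The Cauchy problem}.
Smooth solutions of \eqref{VM} exist locally \cite{Wol}, and they continue as long as the momenta stay bounded, by a theorem of Glassey and Strauss \cite{GS1}; see also \cite{BGP}. Global weak solutions were constructed in \cite{DL}. The recent preprint \cite{OAI} states global regularity for one species and large data of finite energy, with smoothness on each finite time interval.

\smallskip
{\it Small solutions without a background field}.
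Global existence and decay are due to Glassey and Strauss \cite{GS2}, following the work of Bardos and Degond \cite{BD} on the Vlasov--Poisson system. Bigorgne \cite{Big1} and Wang \cite{Wang} obtained sharp decay without support assumptions, and Wei and Yang \cite{WY} allowed a large Maxwell field. Modified scattering and finer asymptotics are proved in \cite{Big2,PBA,Bre,MPB}. In all these results the field decays at spatial infinity and the plasma disperses in three directions.

\smallskip
{\it Magnetized plasmas}.
For the Vlasov--Poisson system in a uniform field, Rege \cite{Rege} propagated moments and regularity on finite time intervals, and Bedrossian and Wang \cite{BW} analyzed the linearization at a Maxwellian. Cheverry, Ibrahim and Preissl \cite{CIP,CI} obtained lifespans for \eqref{VM} that are uniform in the strength of the field. Averaged equations have been derived as strong field limits on bounded intervals of a slow time; see \cite{GSR,FS,Bos,HK}. In particular, \cite{BFH} computes the gyroaveraged interaction kernel in the electrostatic case. To our knowledge, Theorem \ref{main} is the first decay result for \eqref{VM} in a uniform magnetic field. Here the field is fixed, and the averaged system arises from the limit $t\to\infty$.

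\smallskip
{\it Dispersion in one direction}.
Along the field lines our problem resembles the screened Vlasov--Poisson equation on the line. For that equation Iacobelli, Rossi and Widmayer \cite{IRW} proved long time stability of the vacuum for analytic data, and Wei \cite{Wei} proved global decay for Gevrey-$2$ data. A nonlinear evolution of the confined variables in logarithmic time also occurs for Schr\"odinger equations on product spaces \cite{HPTV}.

\smallskip
{\it Related techniques}.
Averaging over the gyrophase of one particle is classical \cite{Kru}. In Section \ref{secNF} we correct a transported density by a term whose time derivative cancels an oscillating coefficient of size $1/t$. Ginsberg and Pusateri \cite{GP} use a normal form of this type for the vorticity of water waves. We also use the division of derivatives on the light cone from \cite{GS1,BGP}, an $L^2$ averaging lemma in the spirit of \cite{GLPS}, and regularity measured along the free flow, as in \cite{MV,BMM}. Our radius of regularity shrinks at a rate set by a Lipschitz norm, as for the Euler equations in \cite{KV}.

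\section{Strategy and main propositions}

\subsection{Set-up and main ideas}
For $t>|x_3|$ we write $t=\tau\cosh\eta$, $x_3=\tau\sinh\eta$ and $\sigma=\log\tau$. The symbol $\nabla$ without subscript is the gradient in the two transverse variables, and $(u_1,u_2)^\perp=(-u_2,u_1)$. We usually omit the species index. Let
\[
\cL_\eta(X^0,X_\perp,X^3)=(X^0\cosh\eta-X^3\sinh\eta,\ X_\perp,\ X^3\cosh\eta-X^0\sinh\eta)
\]
be the boost to the frame that moves with the plasma. Let
\[
(\phi,A)(t,x)=\frac1{4\pi}\int_{|\xi|\leq t}J(t-|\xi|,x-\xi)\frac{d\xi}{|\xi|}
\]
be the retarded potentials. For our data they generate $(E,B-e_3)$ inside a forward light cone; see Appendix \ref{applocal}. We define
\begin{equation}\label{defa}
a=(a_0,a_\perp,a_3):=\tau\cL_\eta(\phi,A),\qquad \sj:=\tau\cL_\eta J,\qquad b:=(a,\nabla a,\pa_\tau a,\tau^{-1}\pa_\eta a),
\end{equation}
and, for a particle, $(\gamma,v_\perp,z/\tau):=\cL_\eta(v^0,v)$.

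For an angle $\theta$ and for $0<\omega<1/m$ let
\[
\be=(\cos\theta,\sin\theta),\qquad \varpi=(\omega^{-2}-m^2)^{1/2},\qquad \sv=\omega\varpi\be,\qquad w=q^{-1}\varpi\be^\perp .
\]
Thus $\sv=-q\omega\pa_\theta w$ is the velocity, and $w$ the Larmor vector, of a particle that gyrates with energy $1/\omega$. The \emph{guiding center variables} $(y,\theta,\omega,p)$ are defined by
\begin{equation}\label{coords}
x_\perp=y+w,\qquad v_\perp=|v_\perp|\be,\qquad \gamma=\omega^{-1}-q\tau^{-1}[a_0],\qquad z=p-qa_3.
\end{equation}
Here $[u]:=u(\tau,\eta,y+w)-u(\tau,\eta,y)$. Unless another argument is shown, the potentials and their derivatives are evaluated at $x_\perp=y+w$. Let $g=\mathcal{J}f$, where $dx_\perp dv_\perp dz=\mathcal{J}\,dy\,d\theta\,d\omega\,dp$. The Vlasov equation takes the two forms
\begin{equation}\label{vlasov}
\cT f+\sum_kV^kD_kf=0,\qquad \cT g+\sum_kD_k(V^kg)=0,\qquad \cT:=\tau\pa_\tau-q\tau\omega\pa_\theta ,
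\end{equation}
where $k\in\{y_1,y_2,\theta,\omega,\eta,p\}$, $D_\omega:=\tau^{-1}\pa_\omega$, and $D_k:=\pa_k$ otherwise. We denote the mean in $\theta$ by $\overline u$, and let $u^\circ:=u-\overline u$. The main unknowns are
\[
h:=\int g\,dp,\qquad G:=\overline h .
\]
We call $G$ the guiding center density. Moments are computed with the operator
\[
\cM[u](\tau,\eta,x_\perp):=\iint u(\tau,\eta,x_\perp-w,\theta,\omega)\,d\theta\,d\omega .
\]
With $\cG=-\frac1{2\pi}\log|x_\perp|$, the \emph{gyrokinetic system} for $G=(G_i)$ is
\begin{equation}\label{GK}
\begin{split}
&\pa_\sigma G+\nabla\cdot(U[G]G)=0,\qquad U[G]:=\nabla^\perp\,\overline{(a^*_0-\sv\cdot a^*_\perp)(y+w)},\\
&a^*[G]:=\cG*\sj^*[G],\qquad \sj^*[G]:=\sum_iq_i\cM[(1,\sv,0)G_i].
\end{split}
\end{equation}
The rapidity $\eta$ is only a parameter in \eqref{GK}. If $w$ and $\sv$ are set to zero, the system becomes the $2$d Euler equation for the charge density.

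There are three difficulties.

\setlength{\leftmargini}{1.5em}
\begin{itemize}
\item {\it Shear in the gyrophase}. The gyrofrequency $q\omega$ depends on the energy, so $\pa_\omega f$ has size $\tau$. The energy $\gamma$ varies at the rate $1/\tau$, and the product does not decay. To leading order, however, this rate is the time derivative of the potential along the orbit. The variable $\omega$ in \eqref{coords} absorbs it, and varies at the rate $\tau^{-2}$.

\item {\it Transport across the field}. The remaining terms are of size $\e$ in the time $\sigma$. A normal form reduces their effect on $G$ to \eqref{GK}. The field of a uniformly charged circle has bounded variation, so $U[G]$ is Lipschitz as soon as $G$ is bounded and integrable. Derivatives of $G$ therefore grow only like small powers of $\tau$.

\item {\it Loss of derivatives}. The first two steps lose derivatives, and so does the force along the field. We work with Gevrey norms whose radius is a small negative power of $\tau$. Then only a fraction $1/n$ of the past matters for the derivatives of order $n$. For $n\leq\tau^\delta$ the loss is harmless. For $n\geq\tau^\delta$ we show that the potentials are smaller than $f$ by a factor $\min(n,\tau)$, and that gyrophase mixing gives a further gain for their time derivative.
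\end{itemize}

\subsection{Initial data and main theorem}
Fix $R\geq1$ and $1<s_0<2$. We assume that $f_{i,0}\geq0$, that $\div E_0=\rho_0$ and $\div B_0=0$, and that
\begin{align}
&\operatorname{supp}f_{i,0}\subset\{|x|\leq R,\ |v|\leq R,\ |v_\perp|\geq1/R\},\qquad B_0-e_3=\curl E_0=0\ \text{ for }|x|\geq R,\label{data1}\\
&\sum_i\|\pa^\alpha_{x,v}f_{i,0}\|_{L^2}+\|\pa^\alpha_{x,v}(E_0,B_0-e_3)\|_{L^2_x}\leq\e R^{|\alpha|}(|\alpha|!)^{s_0}\qquad\text{for all }\alpha.\label{data2}
\end{align}

\begin{theorem}\label{mainprecise}
There are $\bar\e,\tau_1,C>0$, depending only on $R$, $s_0$, the masses and the charges, with the following property. If \eqref{data1}--\eqref{data2} hold with $\e\leq\bar\e$, then \eqref{VM} has a unique smooth solution for $t\geq0$, and:
\begin{itemize}
\item[(i)] $\sum_i\int f_i\,dv+|E|+|B-e_3|\leq C\e(1+t)^{-1}$ for all $t\geq0$ and $x\in\R^3$.
\item[(ii)] On the support of $f_i(t)$ we have $|v|\leq C$, $|v_\perp|\geq1/C$ and $|x_\perp|\leq C+C\e\log(1+t)$. Both $v_3$ and $|v_\perp|$ converge along each trajectory in the support.
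\item[(iii)] There is a bounded weak solution $G^\infty$ of \eqref{GK} on $\sigma\geq\log\tau_1$, with $U[G^\infty]$ Lipschitz in $y$, such that for $\tau\geq\tau_1$
\[
\|G(\tau)-G^\infty(\log\tau)\|_{L^\infty}+\big\|\sj(\tau)-\sj^*[G^\infty(\log\tau)]\big\|_{L^\infty}\leq C\e\tau^{-1/4}.
\]
\end{itemize}
\end{theorem}

\begin{remark}
By (ii) and the conservation of mass, the decay rate of the densities in (i) is optimal up to a factor $(1+\e\log t)^2$.

The condition $v_\perp\neq0$ is used in an essential way. The gyrofrequency has a critical point at $v_\perp=0$, where even the free flow mixes gyrophases only at an algebraic rate. We do not treat distributions whose support meets this set, nor data that are less regular than in \eqref{data2}.
\end{remark}

\subsection{Vector fields and function classes}

\subsubsection{Parameters}
Fix $s\in(s_0,2)$ and let $\nu=(2-s)/100$. We then choose, in this order, a small absolute constant $\delta$; a number $\kappa\ll\nu\delta$ such that $n_0:=9/\kappa$ is an integer; a large $L$; a large $\tau_0$; a large $K$; and finally $\bar\e$. We let
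\[
\mu:=\tau^\kappa,\qquad \tau_1:=\tau_0^2,\qquad \e_1:=K\e .
\]
Constants in $\les$ may depend on $R$, $s_0$, the masses, the charges and the parameters up to $L$. They do not depend on $\tau_0$, $K$, $\e$, the time or the order of differentiation. We write $X\lea Y$ if $X\les\mu^CY$ with an \emph{absolute} exponent $C$. Such factors are small compared with $\tau^{\nu\delta/4}$.

The free flow conserves $|v_\perp|$, $v_3$, $z=tv_3-x_3v^0$ and $x_\perp-q^{-1}(v_\perp)^\perp$. Hence we can fix $\eta_0$, and for each species compact intervals $I'\Subset I\Subset(0,1/m)$, so that free trajectories from the support satisfy $|\eta|\leq\eta_0-2$ for large $\tau$, while $1/\gamma$ stays in a compact subset of the interior of $I'$. Functions on phase space, and functions of $(t,x)$, are measured respectively on
\[
\Omega_\tau=\{|y|\leq\log\tau,\ |\eta|\leq\eta_0,\ \omega\in I,\ |p|\leq\mu\},\qquad
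\cB_\tau=\{|x_\perp|\leq2\log\tau,\ |\eta|\leq\eta_0\},
\]
with the Lebesgue measure in the variables on which they depend.

\subsubsection{Vector fields}
Let
\[
S:=\tau\pa_\tau-\omega\pa_\omega,\qquad \Gamma:=(S,\pa_\eta,\pa_{y_1},\pa_{y_2},\pa_\theta,D_\omega,\pa_p).
\]
These are the coordinate fields of $(\sigma,\eta,y,\theta,\tau\omega,p)$, so they commute with each other. They also commute with $\cT$, except that
\begin{equation}\label{shear}
[\cT,D_\omega]=q\pa_\theta-D_\omega .
\end{equation}
On functions of $(t,x)$ we have $S=t\pa_t+x_3\pa_3$ and $\pa_\eta=t\pa_3+x_3\pa_t$, and $\pa_y$ means $\pa_{x_\perp}$. A multi-index that involves only $S,\pa_\eta,\pa_y$ is called a \emph{space-time index}. The index of $D_k$ is denoted by $\iota_k$. For a multi-index $\alpha$ we always write $n=\max(|\alpha|,1)$, and we define
\begin{equation}\label{weights}
\begin{split}
&\ang\alpha:=3(\alpha_S+\alpha_\eta)+2(|\alpha_y|+\alpha_\theta+\alpha_\omega)+\alpha_p,\qquad \Lambda:=\tau^\delta+\min(n,\tau),\\
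&M_\alpha:=L^{\alpha_\theta+2\alpha_\omega}(n!)^sn^{\alpha_S},\qquad W_\alpha(\tau):=M_\alpha\,\mu^{(\ang\alpha-n_0)_+}.
\end{split}
\end{equation}
The factor $n^{\alpha_S}$ makes $\nabla$ of lower order than $S$. This is needed because $S$ acts on $w$. The shift by $n_0$ gives a gain when two highly differentiated functions are multiplied.

\subsubsection{Classes of functions}
Let
\[
\|u\|_{\alpha,\tau}:=\Big(n\int_{\tau/2}^\tau\|\Gamma^\alpha u(\tau')\|_{L^2}^2\frac{d\tau'}{\tau'}\Big)^{1/2}.
\]
A \emph{weight} is a positive function $P(n,\tau)$ that changes by a bounded factor when $n$ or $\tau$ changes by a factor at most $2$. A \emph{coefficient} is a real analytic function $c$ of $(\eta,\theta,\omega)$, and possibly of a direction $\hat\xi\in\mathbb S^2$. Whenever a function depends on $\hat\xi$, its bounds are understood to hold on a complex neighborhood of the sphere.

\begin{defi}\label{defclasses}
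We write $u\in\cO(P)$ if $\|u\|_{\alpha,\tau}\lea PW_\alpha$ for all $\alpha$ and $\tau$. We write $u\in\cO_*$ if $u\in\cO(\e_1(n\Lambda)^C)$ with an absolute $C$, and $\cN:=\tau^{-1}\cO_*$. We call $u$ a \emph{multiplier of size $A$} if
\[
\|\Gamma^\alpha u\|_{L^\infty}\leq A\quad\text{for }\ang\alpha\leq n_0,\qquad
\|\Gamma^\alpha u\|_{L^\infty}\leq A\tau^2n^{C_0}W_\alpha\quad\text{for all }\alpha .
\]
Here $C_0$ is a large absolute constant.
\end{defi}

For $u=u(\hat\xi;t,x)$ compactly supported in the sets $\cB_\tau$, and $l=1,2$, we let
\begin{equation}\label{defQ}
\cQ_l[u](t,x):=\tau\int_{\R^3}|\xi|^{-l}\,(\tau^{-1}u)\big(\xi/|\xi|;\,t-|\xi|,x-\xi\big)\,d\xi .
\end{equation}
Thus $a=\frac1{4\pi}\cL_\eta\cQ_1[\cL_{-\eta}\sj]$ on $\cB_\tau$ for $\tau\gg\tau_0$. Indeed, a source point $(t',x')$ satisfies $t'+|x'|\geq t-|x|\gtrsim\tau$, so only times $\tau'\approx\tau$ contribute. The domain of integration lies in $\{|\xi_\perp|\les\log\tau,\ |\xi_3|\les\tau\}$, and on this set
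\begin{equation}\label{kernels}
\int|\xi|^{-1}d\xi+\int|\xi|^{-2}d\xi+\int_{|\xi|\geq1/\tau}|\xi|^{-3}d\xi\les\log^3\tau .
\end{equation}

The following rules are proved in Appendix \ref{appcalc} and are used throughout.

\begin{lemma}[Rules of calculus]\label{rules}
Let $P$ be a weight.
\begin{itemize}
\item[(a)] If $\|\Gamma^\alpha u\|_{L^2}\lea PW_\alpha$ at each time, then $u\in\cO(P)$. If $u\in\cO(P)$, then
\[
\int_{\tau/2}^\tau\|\Gamma^\alpha u\|_{L^2}\frac{d\tau'}{\tau'}\lea n^{-1}PW_\alpha .
\]
\item[(b)] If $u\in\cO(P)$, then $D_ku\in\cO(n^sP)$, $Su\in\cO(n^{1+s}P)$ and $\tau^{\pm1}u\in\cO(\tau^{\pm1}P)$.
\item[(c)] Let $u\in\cO(P)$. If $u$ is a function of $(t,x)$, then $\|\Gamma^\alpha u\|_{L^\infty}\lea n^CPW_\alpha$, and $u(y+w)$ obeys the same bound. If $u$ is compactly supported in $\Omega_\tau$, then $\|\Gamma^\alpha u\|_{L^2}+\tau^{-1/2}\|\Gamma^\alpha u\|_{L^\infty}\lea n^CPW_\alpha$.
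\item[(d)] The class $\cO(P)$ is preserved by multiplication by coefficients and by $x_\perp$, by the mean and the mean-free primitive in $\theta$, and by the substitutions $x_\perp=y$ and $x_\perp=y+w$. On compactly supported functions it is preserved by $\int dp$, $\cM$, $\cQ_1$, $\cQ_2$ and $\nabla\cG*$.
\item[(e)] If $\|\Gamma^\alpha u\|_{L^\infty}\lea(n\Lambda)^CW_\alpha$ for all $\alpha$, then $u\,\cO_*\subset\cO_*$.
\end{itemize}
\end{lemma}

Only finitely many absolute exponents occur in the proof. By (c), we can therefore fix $\delta$ so small that for $u\in\cN$, of either type in (c),
\begin{equation}\label{negl}
\|\Gamma^\alpha u\|_{L^\infty}\leq\e_1\tau^{-2/5}W_\alpha\qquad\text{if }n\les\tau^{2\delta}.
\end{equation}
In particular, the left-hand side is at most $\e_1\tau^{-1/3}$ when $\ang\alpha\leq n_0+6$.

\subsection{A priori assumptions}
We assume that, on an interval $[\tau_0,\tau_*]$ with $\tau_*\geq\tau_1$, the support of $f$ lies in the interior of $\Omega_\tau$, and
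\begin{alignat}{2}
&\|\Gamma^\alpha a\|_{L^\infty}\leq\e_1\mu^{1/10},&&\qquad\ang\alpha\leq n_0+6,\label{A1}\\
&\|\Gamma^\alpha f\|_{L^\infty}\leq\e_1\mu^{1/10},&&\qquad\ang\alpha\leq n_0+3,\label{A2}\\
&\|\Gamma^\alpha f\|_{L^2}\leq\e_1\Lambda W_\alpha,&&\qquad\text{for all }\alpha,\label{A3}\\
&\|b\|_{\alpha,\tau}\leq\e_1\Lambda^\nu W_\alpha,\qquad\|Sa\|_{\alpha,\tau}\leq\e_1n\Lambda^{1-\nu}W_\alpha,&&\qquad\text{for all }\alpha.\label{A4}
\end{alignat}
Some estimates at time $\tau$ use information on an interval $[\tau/C,\tau]$. This happens a bounded number of times, so all statements about the classes $\cO(P)$ below hold for $\tau_0^{3/2}\leq\tau\leq\tau_*$.

\subsection{The main propositions}

\subsection*{Step 1: Local theory and the transport coefficients}
The next proposition is proved in Appendix \ref{applocal}.

\begin{prop}[Local theory]\label{proplocal}
If $K$ is large and $\e$ is small, the solution exists beyond the time $\tau_1$. For $\tau_0/2\leq\tau\leq\tau_1$, the support of $f$ lies in $\{|y|+|p|\les1,\ |\eta|\leq\eta_0-1,\ \omega\in I'\}$, and
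\[
\|\Gamma^\alpha(f,g,b,Sa)\|_{L^\infty}\leq\e_1\tau_1^{-1}n^{-1}W_\alpha\qquad\text{for all }\alpha .
\]
If the a priori assumptions hold on $[\tau_0,\tau_*)$ with an extra factor $1/2$, and the support stays away from $\pa\Omega_\tau$, then the solution and the assumptions extend beyond $\tau_*$.
\end{prop}

From now on the a priori assumptions are in force. Let $\mathcal H:=\be^\perp\cdot\nabla a_0+\omega\varpi\curl a_\perp$. The leading parts of the $V^k$ are
\begin{equation}\label{V0}
\begin{split}
&V_0^y=-\Big(\frac q\varpi[a_0]+\mathcal H\Big)\be,\qquad V_0^\theta=-q^2\omega^2[a_0]-\frac q\varpi\mathcal H,\qquad V_0^\eta=0,\qquad V_0^p=-q\pa_\eta(a_0-\sv\cdot a_\perp),\\
&V_0^\omega=-q\omega^2\big([Sa_0-a_0]-\sv\cdot(Sa_\perp-a_\perp)-V_0^y\cdot\nabla a_0(y)\big).
\end{split}
\end{equation}
Here $S$ is applied to $a$ before the substitution $x_\perp=y+w$. None of these functions depends on $p$.

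\begin{prop}[Structure of the equation]\label{propstructure}
The change of variables \eqref{coords} is well defined, $\mathcal J\approx1$, and the following hold.
\begin{itemize}
\item[(a)] The remainders $\cE^k:=V^k-V_0^k$ satisfy $\|\Gamma^\alpha\cE^k\|_{L^\infty}\lea\tau^{-1}$ for $\ang\alpha\leq n_0+3$. For all $\alpha$ they satisfy $\|\Gamma^\alpha\cE^k\|_{L^\infty}\lea\tau^{-1}(n\Lambda)^CW_\alpha$.
\item[(b)] Each $V^k$ lies in $\cO(n\Lambda^{1-\nu})$ and is a multiplier of size $\mu^{1/2}$. The functions $f$, $D_kf$ and $g$ are multipliers of size $\lea\e_1$.
\item[(c)] For every analytic $\psi(\hat\xi,v)$ there is a coefficient $c$ such that $\tau\int\psi f\,dv-\cM[ch]$ and $\tau\int\psi\,(E,B-e_3)f\,dv$ lie in $\cO(\e_1\Lambda/\tau)$. In particular,
\begin{equation}\label{current}
\sj-\sum_iq_i\cM[(1,\sv,0)h_i]\in\cO(\e_1\Lambda/\tau).
\end{equation}
\item[(d)] With $Y^k:=\int V^kg\,dp$ we have
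\begin{gather}
\cT h=-Z,\qquad Z:=\nabla\cdot Y^y+\pa_\theta Y^\theta+D_\omega Y^\omega+\pa_\eta Y^\eta,\label{heq}\\
h,\ Y^y,\ Y^\theta,\ \tau Y^\eta,\ \overline{V_0^y}\,G\in\cO(\e_1\Lambda),\qquad Y^\omega\in\cO\big(\e_1\Lambda\min(n,\tau)\big).\label{Ybounds}
\end{gather}
\end{itemize}
\end{prop}

The proof is a computation, given in Appendix \ref{appeq}.

\subsection*{Step 2: High order derivatives of the potentials}

\begin{prop}\label{prophigh}
We have
\[
b\in\cO\big(\e_1\Lambda(n^{-1}+\tau^{-1})\big),\qquad Sa\in\cO\big(\e_1\Lambda(n^{s/2}+n^{1+s}\tau^{-1})\big).
\]
\end{prop}

This is proved in Section \ref{secpot}. It improves the bound on $b$ only for $n\geq\tau^\delta$.

\subsection*{Step 3: The normal form and the lower order derivatives}

\begin{prop}[Renormalized equation]\label{propNF}
There is $\tG(\tau,\eta,y,\omega)$, compactly supported in $\Omega_\tau$, such that
\begin{gather}
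\tG-G,\qquad \sj-\sj^*[\tG],\qquad \nabla a-\nabla a^*[\tG],\qquad a_\perp-a_\perp^*[\tG]\quad\text{belong to }\cN,\label{NF1}\\
\cR:=\tau\pa_\tau\tG+\nabla\cdot(U[\tG]\tG)\in\cN,\qquad \tau\pa_\tau\tG+\nabla\cdot(\overline{V_0^y}\,G)\in\cN .\label{NF2}
\end{gather}
\end{prop}

We call a function \emph{slow} if its supremum is $\les\e_1\tau^{C\e_1}\log^C\tau$ for some $C\les1$.

\begin{prop}\label{proplow}
For $\tau_1\leq\tau\leq\tau_*$ the following hold.
\begin{itemize}
\item[(a)] $\sup_\eta\|\tG\|_{L^1\cap L^\infty(dy\,d\omega)}\les\e_1$, and $|V_0^y|+|D_lV_0^k|\les\e_1$ for $k,l\in\{y_1,y_2,\theta,\omega\}$.
\item[(b)] $\Gamma^\alpha\tG$, $\Gamma^\alpha\sj$ and $\Gamma^\alpha a$ are slow for space-time indices with $\ang\alpha\leq n_0+6$.
\item[(c)] $\|b\|_{\alpha,\tau}\lea\e_1\tau^{\nu\delta/2}W_\alpha$ for $n\leq\tau^\delta$.
\end{itemize}
\end{prop}

These two propositions are proved in Sections \ref{secNF} and \ref{secG}.

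\subsection*{Step 4: The distribution function}

\begin{prop}\label{propf}
For $\tau_1\leq\tau\leq\tau_*$ the bounds \eqref{A2}--\eqref{A3} hold with an extra factor $1/2$, and the support of $f$ stays away from $\pa\Omega_\tau$. Along trajectories in the support,
\begin{equation}\label{traj}
|y|\les1+\e_1\log\tau,\qquad |d\eta/d\tau|+|d\omega/d\tau|\leq\tau^{-3/2}.
\end{equation}
\end{prop}

This is proved in Section \ref{secf}.

\subsection*{Step 5: Closing the bootstrap}
Proposition \ref{proplow}(b) improves \eqref{A1}. Propositions \ref{prophigh} and \ref{proplow}(c) give $b\in\cO(\e_1\tau^{\nu\delta/2})$, which improves the first bound in \eqref{A4}. For the second bound it suffices to show that
\begin{equation}\label{Sgoal}
Sa\in\cO(\e_1n\Lambda^{1-2\nu}).
\end{equation}
Since $a$ and $\tau^{-1}Sa$ are components of $b$, we know that $Sa\in\cO(\e_1\min(n^{1+s},\tau)\Lambda^\nu)$. Recall that $s/2=1-50\nu$.
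\begin{itemize}
\item If $n\leq\Lambda^{1/2}$, then $n^s\leq\Lambda^{1-50\nu}$, and \eqref{Sgoal} follows.
\item If $n\geq\tau^{1/2+2\nu}$, then $\tau\leq\Lambda^{2-3\nu}\leq2n\Lambda^{1-3\nu}$, and \eqref{Sgoal} follows again.
\item Otherwise $n^{s/2-1}\leq\Lambda^{-25\nu}$ and $n^s/\tau\leq\tau^{-46\nu}\les\Lambda^{-2\nu}$, so Proposition \ref{prophigh} gives \eqref{Sgoal}.
\end{itemize}
By Propositions \ref{proplocal} and \ref{propf}, the solution is global and all the bounds hold with $\tau_*=\infty$. Theorem \ref{mainprecise} is deduced from them in Section \ref{secend}.

\section{Estimates for the potentials}\label{secpot}

In this section we prove Proposition \ref{prophigh}. All multi-indices are space-time indices.

\subsection{Division on the light cone}
Let $\cY=\nabla_x+\hat\xi\pa_t$. Since $(\cY u)(t-|\xi|,x-\xi)=-\nabla_\xi\big(u(t-|\xi|,x-\xi)\big)$, these fields can be integrated by parts in \eqref{defQ}. If $T=T^0\pa_t+T'\cdot\nabla_x$ is timelike, then
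\begin{equation}\label{GSsplit}
\pa_t=\frac{T-T'\cdot\cY}{T^0-T'\cdot\hat\xi},\qquad \nabla_x=\cY-\hat\xi\pa_t .
\end{equation}
This is the decomposition of \cite{GS1}. The second identity gives
\begin{equation}\label{gradQ}
\nabla\cQ_1[u]=\cQ_2[u']-\cQ_1\big[\hat\xi_\perp\,\tau\pa_t(\tau^{-1}u)\big],
\end{equation}
where $u'$ is obtained from $u$ by a first order operator in $\hat\xi$. As $\tau\pa_t=\cosh\eta\,S-\sinh\eta\,\pa_\eta$, it follows that
\begin{equation}\label{gradQ2}
\nabla\cQ_1:\ \cO(P)\longrightarrow\cO\big(P(1+n^{1+s}/\tau)\big).
\end{equation}

We write $\cK_l[\Xi]$ for any sum of terms $\cQ_l\cM[c\,\Xi]$ with coefficients $c$.

\begin{lemma}\label{lemdiv}
Let $\Xi(\tau,\eta,y,\theta,\omega)$ be compactly supported, and let $\pa$ be one of $\pa_{y_1},\pa_{y_2},\pa_\tau,\tau^{-1}\pa_\eta,\pa_\theta,\pa_\omega$. Then
\begin{equation}\label{div}
\cK_1[\pa\Xi]=\cK_2[\Xi]+\cK_1[\Xi]+\cK_1[\tau^{-1}\Xi]+\cK_1[\tau^{-1}\cT\Xi].
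\end{equation}
The new coefficients are bounded by the $C^2$ norm of the old one. The same holds with all subscripts raised by one if the kernels are smoothly cut off near $\xi=0$.
\end{lemma}

\begin{proof}
Let $\Xi'$ be $\Xi$ evaluated at $y=x_\perp-w$. Then $(\pa_\theta\Xi)'=\pa_\theta\Xi'+\pa_\theta w\cdot\nabla\Xi'$, and likewise for $\pa_\omega$. After an integration by parts in $\theta$ or $\omega$, we may thus assume that $\pa$ is a Cartesian derivative of $\Xi'$. The field $T=\pa_\tau+\sv\cdot\nabla$ is uniformly timelike, and
\[
T\Xi'=q\omega\pa_\theta\Xi'+\tau^{-1}(\cT\Xi)'.
\]
We use \eqref{GSsplit}, and integrate by parts in $\theta$ and in $\xi$. A derivative in $\xi$ costs $|\xi|^{-1}$ when it falls on the kernel, the cutoff or $\hat\xi$. It costs $\tau^{-1}$ when it falls on a function of $\eta$ or a power of $\tau$.
\end{proof}

\subsection{Mixing of the gyrophase}

\begin{lemma}\label{lemmix}
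Let $\Xi$ be supported in $\{\omega\in I\}$ and let $c(\eta,\theta,\omega)$ be bounded. Then, for $0<T<\tau$,
\[
\Big(\int_T^\tau\|\cM[c\,\Xi^\circ]\|_{L^2}^2\,d\tau'\Big)^{1/2}\les\|c\|_{L^\infty}\Big(\|\Xi(T)\|_{L^2}+\int_T^\tau\|\cT\Xi\|_{L^2}\frac{d\tau'}{\tau'}\Big).
\]
\end{lemma}

\begin{proof}
By Duhamel's formula we may assume that $\cT\Xi=0$, so that $\Xi^\circ=\sum_{l\neq0}\Xi_l(\eta,y,\omega)e^{il(\theta+q\omega\tau)}$. Fix $\eta$, take the Fourier transform in $x_\perp$, and fix the frequency. The moment becomes $\sum_{l\neq0}F_l(\tau)$, where
\[
F_l(\tau)=\int_Ic_l(\omega)\widehat{\Xi}_l(\omega)e^{ilq\omega\tau}d\omega,\qquad|c_l|\leq2\pi\|c\|_{L^\infty}.
\]
By Plancherel, $\|F_l\|_{L^2(\R)}^2\les|l|^{-1}\|c\|^2_{L^\infty}\|\widehat\Xi_l\|^2_{L^2(I)}$. The time frequencies of $F_l$ lie in $lqI$, and each point of $lqI$ belongs to $O(|l|)$ of these intervals. By Cauchy--Schwarz, $\|\sum F_l\|_{L^2}^2\les\sum|l|\|F_l\|_{L^2}^2$. It remains to integrate in $\eta$ and in the transverse frequency.
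\end{proof}

\subsection{The smoothing estimate}

\begin{lemma}\label{lemsmooth}
For $l=1,2$ we have
\[
\cK_l[h]\in\cO\big(\e_1\Lambda(n^{-1}+\tau^{-1})\big),\qquad
\cK_l[h^\circ]\in\cO\big(\e_1\Lambda((n\tau)^{-1/2}+\tau^{-1})\big).
\]
\end{lemma}

\begin{proof}
Fix $\tau$. Choose $T\approx\tau$ so that only times in $[2T,\tau]$ contribute to the values of $\cK_l$ on $[\tau/2,\tau]$. By Lemma \ref{lemcomm} it suffices to estimate $\cK_l[\Gamma^\alpha h]$ and $\cK_l[\Gamma^\alpha h^\circ]$ in place of $\Gamma^\alpha\cK_l[h]$ and $\Gamma^\alpha\cK_l[h^\circ]$, for coefficients bounded in $C^2$. There may also be factors that depend only on $x_\perp$ and are bounded in $C^2$. They stand outside $\cM$ and do not affect the argument. Let
\[
N(u):=\Big(n\int_T^\tau\|u\|_{L^2}^2\frac{d\tau'}{\tau'}\Big)^{1/2}.
\]

{\it Step 1: $\Gamma^\alpha h$ is a divergence}.
Let $\Xi^0$ solve $\cT\Xi^0=0$ with $\Xi^0(T)=\Gamma^\alpha h(T)$. With zero data at time $T$, and $\tau'$ the running time, solve
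\[
\cT\Xi^y=-\Gamma^\alpha Y^y,\quad \cT\Xi^\eta=-\Gamma^\alpha Y^\eta,\quad \cT\Xi^\omega=-\frac1{\tau'}\Gamma^\alpha Y^\omega,\quad
\cT\Xi^\theta=-\Gamma^\alpha Y^\theta-q\tau'\Xi^\omega .
\]
We have $[\cT,\pa_\omega]=q\tau'\pa_\theta$, and $\Gamma^\alpha$ commutes with $\cT$. Hence \eqref{heq} gives
\begin{equation}\label{hdiv}
\Gamma^\alpha h=\Xi^0+\nabla\cdot\Xi^y+\pa_\theta\Xi^\theta+\pa_\omega\Xi^\omega+\frac1{\tau'}\pa_\eta(\tau'\Xi^\eta).
\end{equation}
We claim that every $\Xi\in\{\Xi^0,\Xi^y,\Xi^\theta,\Xi^\omega,\tau'\Xi^\eta\}$ satisfies
\begin{equation}\label{Xibounds}
N(\Xi)+\|\Xi(T)\|_{L^2}+\int_T^\tau\|\cT\Xi\|_{L^2}\frac{d\tau'}{\tau'}+\frac1nN(\cT\Xi)\lea\frac{\e_1\Lambda}nW_\alpha(\tau).
\end{equation}
The free flow preserves $L^2$ norms. For $\Xi^0$, the claim follows from Lemma \ref{rules}(c) and $W_\alpha(T)\les2^{-\kappa n}W_\alpha(\tau)$. For $\Xi^y$, $\Xi^\omega$ and $\tau'\Xi^\eta$, it follows from \eqref{Ybounds} and Lemma \ref{rules}(a), using $Y^\omega\in\cO(\e_1\Lambda\tau)$. The other bound $Y^\omega\in\cO(\e_1\Lambda n)$ gives $\|\tau'\Xi^\omega(\tau')\|_{L^2}\lea\e_1\Lambda W_\alpha(\tau')$. So both source terms for $\Xi^\theta$ obey the same bound, and the claim holds for $\Xi^\theta$ too.

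{\it Step 2: Division}.
The part of $\cK_2$ with $|\xi|\leq2/\tau$ contributes $\les\tau^{-1}N(\Gamma^\alpha h)\lea\e_1\Lambda\tau^{-1}W_\alpha$. In the remaining part, and in $\cK_1$, we insert \eqref{hdiv} and apply Lemma \ref{lemdiv}. We then use Minkowski's inequality in $\xi$, for the $L^2$ norm in space-time, together with \eqref{kernels}. This gives the bound
\[
\log^3\tau\ \sum_\Xi\Big(\sup_{|c|\les1}N(\cM[c\,\Xi])+\tau^{-1}N(\cT\Xi)\Big).
\]
The first assertion follows from \eqref{Xibounds}. For the second one, each $\Xi$ is replaced by $\Xi^\circ$. By Lemma \ref{lemmix} and \eqref{Xibounds},
\[
N(\cM[c\,\Xi^\circ])\lea(n/\tau)^{1/2}\,n^{-1}\e_1\Lambda W_\alpha .\qedhere
\]
\end{proof}

\subsection{Proof of Proposition \ref{prophigh}}
By \eqref{current} and Lemma \ref{lemsmooth}, $a$ lies in the class claimed for $b$. For the derivatives of $a$ we use \eqref{GSsplit} with $T=\pa_t+\hat v\cdot\nabla_x$, in the original variables. Since $Tf=-\nabla_v\cdot(q(E+\hat v\times B)f)$, integration by parts in $\xi$ and $v$ shows that $\tau\pa_{t,x}(\phi,A)$ is a sum of terms
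\[
\cQ_2\Big[\tau\int\psi f\,dv\Big],\qquad \cQ_1\Big[\tau\int\psi f\,dv\Big],\qquad \cQ_1\Big[\tau\int\psi\,(E,B-e_3)f\,dv\Big],
\]
with analytic $\psi(\hat\xi,v)$. Proposition \ref{propstructure}(c) and Lemma \ref{lemsmooth} now give the bound on $b$.

We turn to $Sa$. Let $P_1=\e_1\Lambda(1+n^{1+s}/\tau)$. Integrating by parts in $\theta$ and $\omega$, and using \eqref{Ybounds}, we find
\[
\cM[c\overline Z],\ \cM[cZ^\circ]\in\nabla\cdot\cO(\e_1\Lambda)+\cO(P_1).
\]
Hence, by \eqref{gradQ2},
\begin{equation}\label{KZ}
\cK_1[\overline Z]\in\cO(P_1),\qquad \cK_1[\tau^{-1}Z^\circ]\in\cO(P_1/\tau).
\end{equation}
By \eqref{current}, up to coefficients that depend on $\eta$,
\[
a=\cK_1[G]+\cK_1[h^\circ]+\cO(\e_1\Lambda/\tau).
\]
The field $S$ maps the last term into $\cO(P_1)$.

For the first term we use the homogeneity $(S+x_\perp\cdot\nabla)\cQ_1=\cQ_1(S+x_\perp\cdot\nabla+2)$, that is,
\[
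S\cQ_1[u]=\cQ_1[Su]+\nabla\cdot\cQ_1[x_\perp u]-x_\perp\cdot\nabla\cQ_1[u].
\]
For $u=\cM[cG]$ we have $Su=-\cM[c\overline Z]$. So $S\cK_1[G]\in\cO(P_1)$ by \eqref{gradQ2} and \eqref{KZ}.

We bound the second term in two ways. Lemmas \ref{lemsmooth} and \ref{rules}(b) give
\[
S\cK_1[h^\circ]\in\cO\big(\e_1\Lambda n^{1+s}(n\tau)^{-1/2}+P_1\big).
\]
On the other hand, $S=\tau\pa_\tau$ and $\pa_\tau$ is a combination of $\pa_t$ and $\pa_3$. These derivatives pass under the integral in \eqref{defQ}, up to terms with a factor $\tau^{-1}$. We apply \eqref{div} with $\Xi=h^\circ$, and then Lemma \ref{lemsmooth} and \eqref{KZ}. This gives
\[
S\cK_1[h^\circ]\in\cO\big(\e_1\Lambda\tau(n\tau)^{-1/2}+P_1\big).
\]
Since $\min(n^{1+s},\tau)(n\tau)^{-1/2}\leq n^{s/2}$, the proof is complete. \hfill$\Box$

\section{The normal form}\label{secNF}

We now prove Proposition \ref{propNF}. In this section any fixed loss of derivatives is allowed. Note that $Z\in\cO_*$, and that \eqref{heq} can be written as
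\begin{equation}\label{homological}
q\omega\,\pa_\theta h=\tau^{-1}(\tau\pa_\tau h+Z).
\end{equation}

\subsection{The current and the potentials}
We solve \eqref{homological} for $h^\circ$ and use $\cM[c\,\tau\pa_\tau u]=S\cM[cu]$. This gives
\begin{equation}\label{oscneg}
\cM[c\,h^\circ]\in\cN,\qquad\text{and so}\qquad \sj-\sj^*[G]\in\cN
\end{equation}
by \eqref{current}. The next lemma shows that retardation is negligible.

\begin{lemma}\label{lemstatic}
If $u\in\cO_*$ is a compactly supported function of $(t,x)$, then $\frac1{4\pi}\nabla\cQ_1[u]-\nabla\cG*u\in\cN$.
\end{lemma}

\begin{proof}
Let $F=\tau^{-1}u$. The difference equals $-\frac\tau{4\pi}\mathcal DF$, where
\[
\mathcal DF=\int\frac{\xi_\perp}{|\xi|^3}\big(F(t-|\xi|,x-\xi)-F(t,x_\perp-\xi_\perp,x_3)\big)d\xi+\int\frac{\xi_\perp}{|\xi|^2}\pa_tF(t-|\xi|,x-\xi)\,d\xi .
\]
In both integrals $|\xi_\perp|\les\log\tau$. In the first one we use the mean value theorem when $|\xi|\ll\tau$, and bound the two terms separately otherwise. We obtain, on $\cB_\tau$,
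\[
|\mathcal DF|\lea\tau^{-1}\sup_{\tau'\leq\tau,\ \tau'\approx\tau}\|(F,SF,\pa_\eta F)(\tau')\|_{L^\infty}.
\]
The operator $\mathcal D$ is a multiple of $\nabla\Box^{-1}-\nabla\cG*$. It therefore commutes with $\nabla$ and $\pa_\eta$, and it is homogeneous of degree one under dilations of space-time. The same bound thus holds for all derivatives by $\nabla$, $\pa_\eta$ and $S+x_\perp\cdot\nabla$. We conclude by \eqref{scaling} and Lemma \ref{rules}(c).
\end{proof}

Let $r=|w|$ and let $\mathbf 1_r$ be the indicator of the disc of radius $r$. By the divergence theorem,
\begin{equation}\label{magnetization}
\int_0^{2\pi}\sv\,G(x_\perp-w)\,d\theta=q\omega\nabla^\perp(\mathbf 1_r*G).
\end{equation}
So $\sj^*_\perp[G]=\nabla^\perp\Psi$ with $\Psi$ compactly supported, and $\Psi\in\cO_*$ by Poincar\'e's inequality. We apply Lemma \ref{lemstatic} to $\cL_{-\eta}\sj^*[G]$ and to $\Psi$. With \eqref{oscneg} this gives
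\begin{equation}\label{astar}
\nabla a-\nabla a^*[G]\in\cN,\qquad a_\perp-a^*_\perp[G]\in\cN .
\end{equation}

\subsection{Renormalization of the averaged equation}
We take the mean of \eqref{heq} in $\theta$. By Proposition \ref{propstructure}(a),
\begin{equation}\label{meaneq}
\tau\pa_\tau G+\nabla\cdot\overline{V_0^yh}+D_\omega\overline{V_0^\omega h}\in\cN .
\end{equation}
The oscillating parts of $V_0$ and $h$ do not decay. However, their product is a time derivative. For $k\in\{y,\omega\}$ let $X^k=(q\omega)^{-1}\pa_\theta^{-1}(V_0^k)^\circ$. By \eqref{homological},
\[
\overline{(V_0^k)^\circ h}=-\overline{X^kq\omega\pa_\theta h}
=-\tau\pa_\tau\big(\tau^{-1}\overline{X^kh}\big)+\tau^{-1}\,\overline{(\tau\pa_\tau X^k-X^k)h-X^kZ}.
\]
In \eqref{V0}, the derivative $\tau\pa_\tau$ falls only on the potentials, where it equals $S$. So $V_0^k$, $X^k$ and their derivatives by $\tau\pa_\tau$ satisfy the hypothesis of Lemma \ref{rules}(e). The last term above is therefore in $\cN$. We define
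\begin{equation}\label{defGt}
\tG:=G-\nabla\cdot\big(\tau^{-1}\overline{X^yh}\big)-D_\omega\big(\tau^{-1}\overline{X^\omega h}\big).
\end{equation}
Then $\tG-G\in\cN$, and \eqref{NF1} follows from \eqref{oscneg} and \eqref{astar}. Since $[D_\omega,\tau\pa_\tau]=D_\omega$, equation \eqref{meaneq} becomes
\[
\tau\pa_\tau\tG+\nabla\cdot(\overline{V_0^y}\,G)+D_\omega(\overline{V_0^\omega}\,G)\in\cN .
\]
The third term is in $\cN$, because $D_\omega=(\tau\omega)^{-1}(\tau\pa_\tau-S)$ and $\tau\pa_\tau G=-\overline Z\in\cO_*$. This proves the second statement in \eqref{NF2}.

It remains to compute the mean drift. We have $\be=-\pa_\theta\be^\perp$ and $\pa_\theta w=-q^{-1}\varpi\be$. Integration by parts in $\theta$ gives
\[
-\frac q\varpi\overline{[a_0]\be}=\overline{(\be\cdot\nabla a_0)\be^\perp},\qquad \overline{(\be\cdot\nabla)a_\perp}=0 .
\]
We also have the identities
\[
\nabla^\perp a_0=(\be\cdot\nabla a_0)\be^\perp-(\be^\perp\cdot\nabla a_0)\be,\qquad
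\nabla^\perp(\be\cdot a_\perp)=\big((\be\cdot\nabla)a_\perp\big)^\perp+(\curl a_\perp)\be .
\]
Hence $\overline{V_0^y}=\nabla^\perp\overline{(a_0-\sv\cdot a_\perp)(y+w)}$. By \eqref{NF1} and Lemma \ref{rules}, $\overline{V_0^y}\,G-U[\tG]\tG\in\cN$. This proves the first statement in \eqref{NF2}. \hfill$\Box$

\section{Estimates for the guiding center density}\label{secG}

In this section we prove Proposition \ref{proplow}. Again only space-time indices are used. We write $U=U[\tG]$, and $\pa_\sigma=\tau\pa_\tau$ at fixed $\omega$. By Proposition \ref{proplocal} and \eqref{negl}, $\|\Gamma^\alpha\tG(\tau_1)\|_{L^\infty}\les\e_1\tau_1^{-2/5}W_\alpha$ for $n\leq\tau_1^{2\delta}$.

\subsection{The linearized gyrokinetic system}
For $r\in\{2,\infty\}$ and a function $H$ of $(y,\omega)\in\R^2\times I$, with one component for each species, let
\[
\|H\|_{X^r}:=\inf\big\{\|H_0\|_{L^1\cap L^r}+\|H_1\|_{L^2\cap L^r}:\ H=H_0+\nabla\cdot H_1\big\}.
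\]
The $X^2$ norm controls the $L^2_\omega H^{-1}_y$ norm, so
\begin{equation}\label{necas}
\|H\|_{L^2}\les\|H\|_{X^2}+\|\nabla H\|_{X^2}.
\end{equation}
The point of these norms is that the next lemma involves no derivative of $G_1$ or $G_2$.

\begin{lemma}\label{lemlin}
We have
\begin{equation}\label{kernelbounds}
\|(\nabla a^*,a^*_\perp)[H]\|_{L^\infty}\les\|H\|_{L^1},\qquad \|\nabla^2a^*[H]\|_{L^r}\les\|H\|_{L^2\cap L^r},\qquad \|U[H]\|_{L^\infty}\les\|H\|_{X^\infty}.
\end{equation}
Let $\|G_1\|_{L^1\cap L^\infty}+\|G_2\|_{L^1\cap L^\infty}\les\e_1$ and
\[
\pa_\sigma H+\nabla\cdot\big(U[G_1]H+U[H]G_2\big)=F .
\]
Then, for $\sigma$ on either side of $\sigma_0$,
\[
\|H(\sigma)\|_{X^r}\les e^{C\e_1|\sigma-\sigma_0|}\|H(\sigma_0)\|_{X^r}+\Big|\int_{\sigma_0}^\sigma e^{C\e_1|\sigma-\sigma'|}\|F(\sigma')\|_{X^r}\,d\sigma'\Big| .
\]
\end{lemma}

\begin{proof}
By Newton's theorem and \eqref{magnetization}, $a^*[H]=\sum_iq_i\int k*H_i\,d\omega$, where
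\[
k_0=-\log\max(|y|,|w|),\qquad k_\perp=-\tfrac12q\omega\,y^\perp\min(1,|w|^2/|y|^2),\qquad k_3=0 .
\]
Here $|w|\approx1$. The functions $\nabla k$ and $k_\perp$ are bounded. The distribution $\nabla^2k$ is a finite measure on a circle plus a function that is $O((1+|y|)^{-2})$. Its Fourier transform is bounded, because $\Delta k$ is a finite measure. These facts give \eqref{kernelbounds}. They also give
\begin{equation}\label{UHG}
\|U[H]G_2\|_{L^2\cap L^r}\les\e_1\|H\|_{X^r},\qquad \|\nabla U[G_1]\|_{L^\infty}\les\e_1 .
\end{equation}
The field $U[G_1]$ is divergence free. We transport $H_0$ by its flow as a scalar, and $H_1$ as a vector field. Then $H_0+\nabla\cdot H_1$ is transported as a scalar. So the transport operator has norm at most $e^{C\e_1|\sigma-\sigma_0|}$ on $X^r$. We conclude by Duhamel's formula, \eqref{UHG} and Gronwall's inequality.
\end{proof}

\subsection{Proof of Proposition \ref{proplow}(a)}
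By \eqref{negl}, $\|\cR\|_{L^1\cap L^\infty}\les\e_1\tau^{-1/3}\log^2\tau$, which is integrable in $\sigma$. As $\nabla\cdot U=0$, equation \eqref{NF2} gives the bound on $\tG$. By \eqref{kernelbounds}, the functions $\nabla a^*$, $\nabla^2a^*$, $a^*_\perp$, $U$ and $\nabla U$ are $O(\e_1)$. Moreover,
\[
Sa^*[\tG]=-a^*[\nabla\cdot(U\tG)]+a^*[\cR],
\]
so \eqref{kernelbounds} also bounds $\nabla Sa^*$ and $Sa^*_\perp$. By \eqref{NF1} and \eqref{negl},
\[
|\nabla a|+|\nabla^2a|+|\nabla Sa|+|a_\perp|+|Sa_\perp|\les\e_1\qquad\text{on }\cB_\tau .
\]
In $V_0^y$, $V_0^\theta$ and $V_0^\omega$, the functions $a_0$ and $Sa_0$ appear only through their gradients and the differences $[\,\cdot\,]$. The bounds on $V_0$ follow.

\subsection{Proof of Proposition \ref{proplow}(b)}
The map $\tG\mapsto U$ is composed of $\cM$, $\nabla\cG*$, the substitution $x_\perp=y+w$, the mean in $\theta$, and multiplications by coefficients. By Lemma \ref{lemcomm},
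\begin{equation}\label{Ucomm}
\Gamma^\alpha U=U[\Gamma^\alpha\tG]+U_\alpha,
\end{equation}
where $U_\alpha$ is a sum of maps of the same kind applied to $\Gamma^\beta\tG$, with $\ang\beta<\ang\alpha$ and $|\beta|\leq|\alpha|$. Thus $H=\Gamma^\alpha\tG$ solves the equation of Lemma \ref{lemlin} with $G_1=G_2=\tG$ and
\begin{equation}\label{Falpha}
F=\Gamma^\alpha\cR-\nabla\cdot\Big(U_\alpha\tG+\sum_{0<\beta<\alpha}\binom\alpha\beta\Gamma^\beta U\,\Gamma^{\alpha-\beta}\tG\Big).
\end{equation}

We show by induction on $\ang\alpha\leq n_0+6$ that $\Gamma^\alpha\tG$ and $\Gamma^\alpha U$ are slow. The case $\alpha=0$ is (a). By the inductive hypothesis, $U_\alpha$ and the expression in parentheses in \eqref{Falpha} are slow. The latter is supported in $|y|\leq\log\tau$. Lemma \ref{lemlin} with $r=\infty$ then shows that $\|H\|_{X^\infty}$ is slow. So is $\Gamma^\alpha U$, by \eqref{kernelbounds} and \eqref{Ucomm}. Next,
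\[
(\pa_\sigma+U\cdot\nabla)\Gamma^\alpha\tG=\Gamma^\alpha\cR-\sum_{\beta\neq0}\binom\alpha\beta\Gamma^\beta U\cdot\nabla\Gamma^{\alpha-\beta}\tG .
\]
The derivative $\nabla\Gamma^{\alpha-\beta}$ has weighted length less than $\ang\alpha$, unless $\Gamma^\beta$ is $\pa_{y_1}$ or $\pa_{y_2}$. In that case $|\Gamma^\beta U|\les\e_1$. Gronwall's inequality completes the induction.

By \eqref{NF1} and Lemma \ref{lemcomm}, $\Gamma^\alpha\sj$ is slow. This also holds for $\tau_1/C\leq\tau\leq\tau_1$, by Proposition \ref{proplocal}. Finally, $\Gamma^\alpha a$ is slow by Lemma \ref{lemcomm} and \eqref{kernels}.

\subsection{Proof of Proposition \ref{proplow}(c)}
Let $P=\tau^{\nu\delta/2}$, and let $\mathcal A$ be the smallest number such that
\begin{equation}\label{defA}
\|\Gamma^\alpha\tG(\tau)\|_{L^2_\eta X^2}\leq\mathcal APW_\alpha\qquad\text{for }\tau_1\leq\tau\leq\tau_*,\quad n\leq\tau^{2\delta}.
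\end{equation}
We claim that $\mathcal A\les\e_1$. Indices with $\ang\alpha\leq n_0$ are covered by (b), so let $\ang\alpha>n_0$. The index $\alpha$ enters the range \eqref{defA} at the time $\tau_\alpha=\max(\tau_1,n^{1/(2\delta)})$.

{\it The bound at the entry time}.
If $\tau_\alpha=\tau_1$ there is nothing to prove. Otherwise we integrate the second equation in \eqref{NF2} over $[\tau_\alpha/2,\tau_\alpha]$. The value at $\tau_\alpha/2$ carries the factor $2^{-\kappa n}$. By \eqref{Ybounds} and Lemma \ref{rules}(a),
\[
\|\Gamma^\alpha\tG(\tau_\alpha)\|_{L^2_\eta X^2}\lea\e_1(1+\Lambda/n)W_\alpha\lea\e_1W_\alpha .
\]
In both cases the norm at time $\tau_\alpha$ is $\les\e_1PW_\alpha$.

{\it The source term}.
If $u$ is supported in $\cB_\tau$, a smooth truncation of the kernel gives
\begin{equation}\label{Hminus}
\|\nabla\cG*u\|_{L^2(\cB_\tau)}\les\log\tau\,\|u\|_{L^2_\eta H^{-1}} .
\end{equation}
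Also, $\cM[c\,\cdot]$ is bounded from $L^2_{\eta,\omega}H^{-1}$ to $L^2_\eta H^{-1}$. So Lemma \ref{lemcomm} and \eqref{defA} give, for $\beta\leq\alpha$,
\begin{equation}\label{UL2}
\|\Gamma^\beta U\|_{L^2}\les\mathcal APW_\beta\log\tau,\qquad\|U_\alpha\|_{L^2}\les\mu^{-1}\mathcal APW_\alpha\log\tau .
\end{equation}
By (b) and Lemma \ref{rules}(c), $\tG$ and $U$ are multipliers of size $\e_1\mu^{1/10}$. We split the sum in \eqref{Falpha} into three parts.
\begin{itemize}
\item If $|\beta|>n/2$, we put $\Gamma^{\alpha-\beta}\tG$ in $L^\infty$ and use \eqref{UL2} and \eqref{leib2}.
\item If $|\beta|\leq n/2$ and $\ang\beta>2$, we put $\Gamma^\beta U$ in $L^\infty$. By \eqref{necas}, $\|\Gamma^{\alpha-\beta}\tG\|_{L^2}\les\mathcal APW_{\alpha-\beta+\iota_{y_1}}$, and we use \eqref{leib3}.
\item If $\ang\beta=2$, we use the same $L^2$ bound, $|\nabla U|\les\e_1$ and \eqref{leib4}.
\end{itemize}
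Altogether, $\|F\|_{L^2_\eta X^2}\les\e_1(1+n\mathcal A)PW_\alpha$.

Since $W_\alpha$ is a constant times $\tau^{\kappa(\ang\alpha-n_0)}$, and $n\leq(n_0+1)(\ang\alpha-n_0)$, we have
\begin{equation}\label{CK}
\int_{0}^\tau nW_\alpha(\tau')\Big(\frac\tau{\tau'}\Big)^{C\e_1}\frac{d\tau'}{\tau'}\leq\frac{2(n_0+1)}\kappa W_\alpha(\tau).
\end{equation}
Lemma \ref{lemlin} with $r=2$ now gives $\mathcal A\les\e_1+\e_1\mathcal A$, which proves the claim.

{\it The potentials}.
Let $n\leq\tau^\delta$. By the claim and Lemma \ref{lemcomm}, $\|\Gamma^\alpha\sj^*[\tG]\|_{L^2_\eta H^{-1}}\les\e_1PW_\alpha$ at all times comparable to $\tau$. For the times before $\tau_1$ we use Proposition \ref{proplocal}. The bound on $\nabla a$ follows from \eqref{NF1} and \eqref{Hminus}. The components $\pa_\tau a$ and $\tau^{-1}\pa_\eta a$ of $b$ lie in $\cN$.

For $a$ itself, let $\chi$ be a cutoff to the unit disc that equals $1$ near the origin. Then
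\[
\sj^*=u_0+\nabla\cdot u_1,\qquad u_0=(\nabla\chi\cdot\nabla\cG)*\sj^*,\qquad u_1=-(\chi\nabla\cG)*\sj^* .
\]
Both convolutions map $H^{-1}$ to $L^2$ and enlarge supports by at most $1$. Since $n^{1+s}\leq\tau$, Lemma \ref{lemcomm} and \eqref{gradQ} give $\|a\|_{\alpha,\tau}\lea\e_1PW_\alpha$. These estimates only use derivatives of order at most $n+1\leq\tau^{2\delta}/C$. \hfill$\Box$

\section{Estimates for the distribution function}\label{secf}

We now prove Proposition \ref{propf}. Let $\mathcal T=\cT+\sum V^kD_k$. By \eqref{vlasov} and \eqref{shear},
\begin{equation}\label{commuted}
(\mathcal T+\alpha_\omega)\Gamma^\alpha f=q\alpha_\omega\Gamma^{\alpha-\iota_\omega+\iota_\theta}f-\sum_k\sum_{\beta\neq0}\binom\alpha\beta\Gamma^\beta V^k\,D_k\Gamma^{\alpha-\beta}f .
\end{equation}
The term $\alpha_\omega$ on the left-hand side has a favorable sign, and we drop it when we integrate along trajectories. Recall that $V_0$ does not depend on $p$, and that $V_0^\eta=0$. So if $0<\ang\beta\leq\ang{\iota_k}$, then either $\Gamma^\beta V_0^k=0$, or both $\Gamma^\beta$ and $D_k$ are among $\pa_y,\pa_\theta,D_\omega$. In the second case Proposition \ref{proplow}(a) gives
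\begin{equation}\label{lip}
\ang\beta=\ang{\iota_k},\qquad|\Gamma^\beta V_0^k|\les\e_1 .
\end{equation}

\subsection{Derivatives of low order}
For $\ell\leq n_0+3$ let
\[
\mathcal A_\ell=\max_{\ang\alpha=\ell}L^{-\alpha_\theta-2\alpha_\omega}\|\Gamma^\alpha f\|_{L^\infty}.
\]
We split $V=V_0+\cE$ in \eqref{commuted}. By Proposition \ref{propstructure}(a), \eqref{A3} and Lemma \ref{rules}(c), the terms with $\cE$ are at most $\e_1\tau^{-1/3}$. The terms with $V_0$ either satisfy \eqref{lip}, or have a slow coefficient and a derivative of $f$ of weighted length less than $\ell$. Hence
\[
\mathcal A_\ell(\tau)\leq C\e_1+\int_{\tau_1}^\tau\Big(\Big(\frac{|q|\ell}L+C\e_1\Big)\mathcal A_\ell+C\e_1\tau'^{C\e_1}\log^C\tau'\sum_{\ell'<\ell}\mathcal A_{\ell'}\Big)\frac{d\tau'}{\tau'} .
\]
We take $L\geq40|q|(n_0+3)/\kappa$. Induction on $\ell$ gives $\mathcal A_\ell\les\e_1\tau^{\kappa/40+C\e_1}\log^C\tau$. This improves \eqref{A2}. It also improves \eqref{A3} for $\ang\alpha\leq n_0$, because $\Lambda\geq\tau^\delta$.

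\subsection{Derivatives of high order}
Let $\ang\alpha>n_0$. The flow of $\mathcal T$ preserves the measure with density $\mathcal J$. So Duhamel's formula holds in $L^2$ with a constant $C_1$ that depends only on $I$. By \eqref{A3}, the first term on the right-hand side of \eqref{commuted} has $L^2$ norm at most $|q|L^{-1}n\e_1\Lambda W_\alpha$.

Consider the terms with $|\beta|\leq n/2$. If $\ang\beta>\ang{\iota_k}$, we use Proposition \ref{propstructure}(b) and \eqref{leib3}. If $\ang\beta\leq\ang{\iota_k}$, we use \eqref{leib4}, with \eqref{lip} for $V_0$ and Proposition \ref{propstructure}(a) for $\cE$. In total these terms are
\[
\les(\mu^{-1/2}+\e_1)\,n\e_1\Lambda W_\alpha .
\]
By \eqref{CK}, the terms considered so far contribute at most $\frac14\e_1\Lambda W_\alpha$ to $\|\Gamma^\alpha f(\tau)\|_{L^2}$. Here we take $L\geq16C_1|q|(n_0+1)/\kappa$, then $\tau_0$ large, and then $\e$ small.

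If $|\beta|>n/2$, we treat $D_kf$ as the multiplier. We use \eqref{leib1}, the bound $V^k\in\cO(n\Lambda^{1-\nu})$, and Lemma \ref{rules}(a) on each of the $O(\log\tau)$ dyadic time intervals. The time integral of these terms is $\lea\e_1\Lambda^{1-\nu}W_\alpha$, which is less than $\frac18C_1^{-1}\e_1\Lambda W_\alpha$. The value at time $\tau_1$ is also negligible, by Proposition \ref{proplocal}. This improves \eqref{A3}.

\subsection{The support}
Along trajectories, the derivative of $(y,\eta,\omega,p)$ in $\sigma$ is $(V^y,V^\eta,\tau^{-1}V^\omega,V^p)$. We have shown that
\[
|V^y|\les\e_1+\tau^{-1/2},\qquad|V^\eta|\lea\tau^{-1},\qquad|V^\omega|+|V^p|\les\mu^{1/2}.
\]
This gives \eqref{traj} and $|p|\les\mu^{1/2}$. Together with the support at time $\tau_1$, these bounds keep the trajectories away from $\pa\Omega_\tau$. \hfill$\Box$

\section{Decay and asymptotics}\label{secend}

We complete the proof of Theorem \ref{mainprecise}. Constants may now depend on all the parameters except $\e$, so $\e_1\approx\e$. Bounded times are covered by Appendix \ref{applocal}. For large times, $t\approx\tau$ on the support of $f$.

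\subsection{Proof of (ii)}
The bounds follow from \eqref{coords} and \eqref{traj}. Along a trajectory, $\eta$ and $\omega$ converge, while $z/\tau$ and $\gamma-1/\omega$ tend to zero. Hence $v_3$ and $|v_\perp|$ converge.

\subsection{Proof of (i)}
By Proposition \ref{propstructure}(c), \eqref{oscneg} and Proposition \ref{proplow},
\begin{equation}\label{Jdecay}
\sup_{x_3}\Big\|\int f_i\,dv\Big\|_{L^1\cap L^\infty(dx_\perp)}\les\frac\e{1+t},\qquad|\pa_tJ|+|\pa_3J|\les\frac\e{(1+t)^{3/2}} .
\end{equation}
The field solves $\Box E=-\nabla_x\rho-\pa_tj$ and $\Box B=\curl j$. By \eqref{data1}--\eqref{data2}, $|\nabla_x^lE_0|\les\e(1+|x|)^{-2-l}$ for $l=0,1$. We use Kirchhoff's formula and write $\nabla=\cY_\perp-\hat\xi_\perp\pa_t$. For $t\geq2$ this gives
\[
|E|+|B-e_3|\les\frac\e t+\int_{|\xi|\leq t}\Big(\frac{|J|}{|\xi|^2}+\frac{|\pa_tJ|+|\pa_3J|}{|\xi|}\Big)(t-|\xi|,x-\xi)\,d\xi .
\]
Suppose first that $|\xi|\geq t/2$ and $1+t-|\xi|\approx2^l$. The integrand is $\les\e t^{-1}2^{-3l/2}$, on a set of volume $\les2^l(1+l)^2$. The sum over $l$ is $\les\e/t$.

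For $|\xi|\leq t/2$ we replace $|J|(t-|\xi|,x-\xi)$ by $|J|(t,x_\perp-\xi_\perp,x_3)$. The error, and the terms with derivatives, are $\les\e t^{-3/2}\log^3t$. After integration in $\xi_3$, the main term is at most
\[
\pi\int|J|(t,x_\perp-\xi_\perp,x_3)\frac{d\xi_\perp}{|\xi_\perp|}\les\frac\e t,
\]
by \eqref{Jdecay}.

\subsection{Proof of (iii)}
We regard $\tG$ as a function of $\sigma$. For large $N$ let $G^N$ solve \eqref{GK} on $[\log\tau_1,N]$ with $G^N(N)=\tG(N)$. It is constructed as for the $2$d Euler equation. Its $L^1\cap L^\infty$ norm is conserved and bounds $\nabla U[G^N]$, by \eqref{kernelbounds}, so it exists on the whole interval. The difference $H=G^N-\tG$ solves
\[
\pa_\sigma H+\nabla\cdot\big(U[G^N]H+U[H]\tG\big)=-\cR,\qquad H(N)=0 .
\]
Lemma \ref{lemlin} and \eqref{negl} give $\|H(\sigma)\|_{X^\infty}\les\e\sigma^2e^{-\sigma/3}$, uniformly in $\eta$ and $N$. Since $\nabla\tG$ is slow, integration along the flow of $U[G^N]$ then gives
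\[
\|H(\sigma)\|_{L^\infty}\leq\int_\sigma^N\big(\|U[H]\|_{L^\infty}\|\nabla\tG\|_{L^\infty}+\|\cR\|_{L^\infty}\big)d\sigma'\les\e e^{-\sigma/4}.
\]
For $N'>N$ we apply Lemma \ref{lemlin} to $G^{N'}-G^N$, starting from the time $N$. We get
\[
\|(G^{N'}-G^N)(\sigma)\|_{X^\infty}\les\e N^2e^{-N/3+C\e N}.
\]
So $G^N$ converges weakly-$*$ to some $G^\infty$, and $U[G^N]$ converges uniformly to $U[G^\infty]$. The limit is a weak solution of \eqref{GK} and obeys the same bounds. Now \eqref{NF1} and \eqref{negl} give (iii). \hfill$\Box$

\appendix

\section{Calculus in the weighted Gevrey classes}\label{appcalc}

\subsection{Products}

\begin{lemma}\label{lemprod}
Let $u$ be a multiplier of size $A$, and let all sums run over $\beta\leq\alpha$ with $|\beta|\leq|\alpha|/2$. Then
\begin{equation}\label{leib1}
\sum\binom\alpha\beta\|\Gamma^\beta u\|_{L^\infty}W_{\alpha-\beta}\les AW_\alpha .
\end{equation}
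If $\ang\alpha>n_0$ and $\iota$ is one of the $\iota_k$, then
\begin{align}
\sum_{\beta\neq0}\binom\alpha\beta\|\Gamma^\beta u\|_{L^\infty}W_{\alpha-\beta}&\les A\mu^{-1}W_\alpha,\label{leib2}\\
\sum_{\ang\beta>\ang\iota}\binom\alpha\beta\|\Gamma^\beta u\|_{L^\infty}W_{\alpha-\beta+\iota}&\les nA\mu^{-1}W_\alpha,\label{leib3}\\
\binom\alpha\beta W_{\alpha-\beta+\iota}&\les n\mu^{\ang\iota-\ang\beta}W_\alpha\qquad\text{if }0<\ang\beta\leq\ang\iota.\label{leib4}
\end{align}
If $u'$ is a multiplier of size $A'$, then $uu'$ is a multiplier of size $\les AA'$. If also $\|u\|_{\alpha,\tau}\leq PW_\alpha$ and $\|u'\|_{\alpha,\tau}\leq P'W_\alpha$ for all $\alpha$, then $\|uu'\|_{\alpha,\tau}\les(AP'+A'P)W_\alpha$. The same holds with $\|\Gamma^\alpha\cdot\|_{L^\infty}$ in place of $\|\cdot\|_{\alpha,\tau}$.
\end{lemma}

\begin{proof}
We have $\sum_{|\beta|=k}\binom\alpha\beta=\binom{|\alpha|}k$. The factors $n^{\alpha_S}$ are submultiplicative. Hence, for $\alpha\neq0$,
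\begin{equation}\label{binom}
\sum_{|\beta|=k}\binom\alpha\beta M_\beta M_{\alpha-\beta}\leq\binom nk^{1-s}M_\alpha,\qquad
\sum_{|\beta|=k}\binom\alpha\beta M_\beta M_{\alpha-\beta+\iota}\les nk^{s-1}\binom{n-1}{k-1}^{1-s}M_\alpha,
\end{equation}
where $k\geq1$ in the second bound. For $k\leq n/2$ these bounds decay exponentially in $k$, so they absorb the factor $k^{C_0}$.

It remains to count powers of $\mu$. If $\ang\beta\leq n_0$, then $\Gamma^\beta u$ contributes none. When $\ang\alpha>n_0$, the other factor gains $\mu^{-1}$ as soon as its weighted length is less than $\ang\alpha$. If $\ang\beta>n_0$, then $\ang{\alpha-\beta}\geq|\beta|\geq n_0/3$, and
\[
(\ang\beta-n_0)+(\ang{\alpha-\beta}+3-n_0)_+\leq(\ang\alpha-n_0)+3-n_0/3 .
\]
As $\mu^{n_0/3}=\tau^3$, this more than compensates the factor $\tau^2$ in Definition \ref{defclasses}. This proves \eqref{leib1}--\eqref{leib4}. The statements on products follow from Leibniz's rule and \eqref{leib1}, applied to the factor with fewer derivatives.
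\end{proof}

\subsection{Commutation with the vector fields}

\begin{lemma}\label{lemcomm}
Let $T$ be multiplication by a coefficient, the substitution $x_\perp=y+w$, the operator $\cM$, or one of $\cQ_1,\cQ_2$. Then $\Gamma^\alpha Tu$ is a finite sum of terms $\lambda\,c\,T[c'\Gamma^\beta u]$, with numbers $\lambda$, factors $c,c'$ of $C^2$ norm at most $1$, $|\beta|\leq|\alpha|$ and $\ang\beta\leq\ang\alpha$. For each weight $P$,
\begin{equation}\label{commsum}
\sum|\lambda|\,P(\max(|\beta|,1),\tau)\,W_\beta\les\Theta\,P(n,\tau)\,W_\alpha .
\end{equation}
In the first three cases $\Theta=1$. If $\alpha$ is a space-time index, then in these cases $c,c'$ are coefficients, and the sum equals $T\Gamma^\alpha u$ plus terms with $\ang\beta<\ang\alpha$. The latter terms satisfy \eqref{commsum} with $\Theta=\mu^{-1}$ when $\ang\alpha>n_0$.

For $\cQ_l$ we have $\Theta=\log^{n_0}\tau$, and $c,c'$ are polynomials in $x_\perp$. The function $u$ may also be differentiated in $\hat\xi$, by operators that are uniformly bounded on analytic functions of $\hat\xi$.
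\end{lemma}

\begin{proof}
Lowering the order by $d$ changes $P$ by at most a fixed power of $1+d$. Such factors are absorbed by the exponential factors below, so we take $P=1$.

{\it Coefficients}. We have $\|\Gamma^\beta c\|_{C^2}\leq C^{k+1}k!$ for $|\beta|=k$. Since $C^kk!\les2^{-k}(k!)^s$, the claim follows from \eqref{binom}.

{\it The substitution and $\cM$}. For any $u$, the chain rule gives
\[
\Gamma^\alpha\big(u(y\pm w)\big)=\sum_{\beta\leq\alpha}\binom\alpha\beta\sum_{|\rho|\leq|\beta|}c_{\beta\rho}\,(\nabla^\rho\Gamma^{\alpha-\beta}u)(y\pm w),
\]
where $\beta$ involves only $S,\pa_\theta,D_\omega$. The value of $c_{\beta\rho}$ at a point is that of $\Gamma^\beta(\pm(w-w_0))^\rho/\rho!$, where $w_0$ is the value of $w$ at the point. With $k=|\beta|$, Cauchy's estimates give
\[
\sum_{|\rho|=l}\|c_{\beta\rho}\|_{C^2}\leq C^{k+1}\frac{k!}{l!}\leq C^{k+1}\frac{|\alpha|!}{(|\alpha|-k+l)!}.
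\]
The sum over $\rho$, taken with the weights $M$, is therefore at most $C^{k+1}n^{-\beta_S}L^{-\beta_\theta-2\beta_\omega}M_\alpha$.

If $u$ is a function of $(t,x)$, only $\beta_\theta=\alpha_\theta$ and $\beta_\omega=\alpha_\omega$ occur. For $\cM$ the index $\alpha$ is a space-time index, so the same is true; here we also use that $\int d\omega/\omega$ commutes with $S$. In both cases $\binom\alpha\beta\leq n^{\beta_S}/\beta_S!$. The sum over $\beta$ converges if $L\geq C$. If $\alpha$ is a space-time index and $\beta\neq0$, some $S$ has been removed or replaced by $\nabla$. So the weighted length drops, which gains $\mu^{-1}$ when $\ang\alpha>n_0$.

{\it The operators $\cQ_l$}. Let $\mathbf S=S+x_\perp\cdot\nabla$ be the generator of dilations. By homogeneity, and by an integration by parts in $\xi_3$,
\[
\mathbf S\cQ_l[u]=\cQ_l[(\mathbf S+3-l)u],\qquad
\pa_\eta\cQ_l[u]=\cQ_l[(\pa_\eta+\mathsf B)u],\qquad \mathsf B=|\xi|\pa_{\xi_3}+(1-l)\hat\xi_3 .
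\]
The operator $\mathsf B$ acts only on $\hat\xi$. Its $k$-th power costs $C^kk!$, and it is treated like a derivative of a coefficient. It remains to pass between $S$ and $\mathbf S$. For a bounded number $\lambda_0$,
\[
\nabla^\rho(S\pm x_\perp\cdot\nabla+\lambda_0)^j=\sum_{k\leq j}\binom jk\big(\pm x_\perp\cdot\nabla\pm|\rho|+\lambda_0\big)^k\nabla^\rho S^{j-k},
\]
and the same holds with $\mathbf S$ in place of $S$. The $k$-th power is a sum of terms $x_\perp^{\rho'}\nabla^{\rho'}$. Those with $|\rho'|=d$ have coefficients of total size at most $C^kn^{k-d}$. We use $\binom jk\leq n^k/k!$ and $n!/(n-k+d)!\geq(n/e)^{k-d}$. The weighted length drops by at least $k$, which gains $\mu^{-(k-n_0)_+}$. So the terms with given $k$, taken with the weights $W$, are bounded by
\begin{equation}\label{scaling}
\frac{C^k}{k!}\,(\log\tau)^k\,\mu^{-(k-n_0)_+}W_\alpha\leq\frac{C^k}{k!}\,(\log\tau)^{\min(k,n_0)}W_\alpha .
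\end{equation}
Thus derivatives by $(S,\pa_\eta,\nabla)$ and by $(\mathbf S,\pa_\eta,\nabla)$ control each other pointwise, up to the factor $\log^{n_0}\tau$. When the two passages are composed the drops in weighted length add up, so the total factor is again at most $\log^{n_0}\tau$.
\end{proof}

\subsection{Proof of Lemma \ref{rules}}
For $\tau'\leq\tau$ with $\tau'\approx\tau$ we have $W_\alpha(\tau')\les(\tau'/\tau)^{\kappa n}W_\alpha(\tau)$. This gives the first part of (a). For the second part, split the interval into pieces of length $1/n$ in $\sigma$, use Cauchy--Schwarz on each piece, and sum the geometric series.

Part (b) follows from \eqref{weights}; powers of $\tau$ are treated like coefficients. Part (c) is Sobolev's embedding in the variables $(\sigma,\eta,x_\perp)$ or $(\sigma,\eta,y,\theta,\tau\omega,p)$, together with Lemma \ref{lemcomm}. The factor $\tau^{1/2}$ comes from the measure $d(\tau\omega)$. Part (d) follows from Lemma \ref{lemcomm}, Minkowski's inequality and \eqref{kernels}. Part (e) follows from the first bound in \eqref{binom}, summed over $0\leq k\leq n$. \hfill$\Box$

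\section{The equations in guiding center variables}\label{appeq}

We prove Proposition \ref{propstructure}.

\subsection{The equations of motion}
With $\tau$ as the time, a particle has the Hamiltonian $\gamma+q\tau^{-1}a_0$. Here $\gamma^2=m^2+|v_\perp|^2+z^2/\tau^2$, and $p=z+qa_3$ is the momentum conjugate to $\eta$. The flow preserves $dx_\perp dv_\perp d\eta\,dz$. With a dot for $d/d\tau$, Hamilton's equations are
\begin{align*}
&\dot x_\perp=v_\perp/\gamma,\qquad\dot\eta=z/(\tau^2\gamma),\qquad
\tau\dot p=-q\big(\pa_\eta a_0-\dot x_\perp\cdot\pa_\eta a_\perp-\tau\dot\eta\,\pa_\eta a_3\big),\\
&\dot v_\perp=-q(\dot x_\perp)^\perp-\frac q\tau\Big(\nabla a_0+(\curl a_\perp)(\dot x_\perp)^\perp+\frac{Sa_\perp-a_\perp}\tau+\dot\eta\,(\pa_\eta a_\perp-\tau\nabla a_3)\Big),\\
&\tau^2\frac d{d\tau}\Big(\gamma+\frac q\tau a_0\Big)=q(Sa_0-a_0)-q\dot x_\perp\cdot(Sa_\perp-a_\perp)-\frac{qz}{\tau\gamma}Sa_3-\frac{z^2}{\tau\gamma}.
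\end{align*}
By \eqref{coords}, $\omega^{-1}$ equals the Hamiltonian minus $q\tau^{-1}a_0(y)$. At fixed $(\tau,\eta,x_\perp,\theta)$ we have
\[
\pa_\omega\gamma=-\omega^{-2}-q\tau^{-1}\pa_\omega w\cdot\nabla a_0(y)<0 .
\]
So \eqref{coords} is a change of variables, and $\mathcal J=\gamma|\pa_\omega\gamma|$. The coefficients in \eqref{vlasov} are
\[
V^y=\tau\dot y,\qquad V^\theta=\tau(\dot\theta+q\omega),\qquad V^\omega=\tau^2\dot\omega,\qquad V^\eta=\tau\dot\eta,\qquad V^p=\tau\dot p .
\]

\subsection{Expansion of the coefficients}
Let $\cF$ denote any finite sum of products of two factors. The first factor is a monomial of bounded degree in $(p,b)$. The second is analytic in $(\hat\xi,\eta,\theta,\omega)$ and in the small variables $(1,p,b)/\tau$. Here $b$ may be evaluated at $y$ or at $y+w$. Let $\cE$ denote any expression
\[
\tau^{-1}(\cF+\cF\,Sa+\cF\,\pa_\eta a).
\]
By \eqref{defa}, each $\cE$ is also of type $\cF$. Taylor's formula and \eqref{coords} give
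\[
\mathcal J=\omega^{-3}+\tau^{-1}\cF,\qquad
\tau\Big(\omega-\frac1\gamma\Big)=-q\omega^2[a_0]+\tau^{-1}\cF,\qquad
\tau(\dot x_\perp-\sv)=-\frac{qm^2\omega^2}\varpi[a_0]\be+\tau^{-1}\cF .
\]
Since $\dot\theta=\be^\perp\cdot\dot v_\perp/|v_\perp|$, we obtain $V^\theta=V_0^\theta+\cE$. Also $V^p=V_0^p+\cE$ and $V^\eta=\tau^{-1}\cF$. Differentiating $y=x_\perp-w$ and $\omega^{-1}$, and using $(m^2+\varpi^2)\omega^2=1$, we find
\begin{align*}
V^y&=\tau(\dot x_\perp-\sv)+q^{-1}\varpi V^\theta\be-\tau^{-1}V^\omega\pa_\omega w=V_0^y-\tau^{-1}V^\omega\pa_\omega w+\cE,\\
V^\omega&=-q\omega^2\big([Sa_0-a_0]-\sv\cdot(Sa_\perp-a_\perp)-V^y\cdot\nabla a_0(y)\big)+\cE .
\end{align*}
This linear system has determinant $1+\tau^{-1}\cF$. Hence $V^y=V_0^y+\cE$ and $V^\omega=V_0^\omega+\cE$.

\subsection{Estimates}
By \eqref{A1}--\eqref{A4} and Lemma \ref{rules}(c), the functions $b$, $Sa$, $\pa_\eta a$, $f$ and $D_kf$ are multipliers of size $\les\e_1\mu^{1/10}$. The function $p$ is a multiplier of size $\mu$. We expand the analytic factors in power series and apply Lemma \ref{lemprod}. The series converge, because $(1,p,b)/\tau$ are multipliers of size $\lea\tau^{-1}$. We find that each $\cF$ is a multiplier of size $\lea1$, and that
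\[
\cF\in\cO(\Lambda^\nu),\qquad\|\Gamma^\alpha\cF\|_{L^\infty}\lea(n\Lambda)^CW_\alpha,\qquad\cF f\in\cO(\e_1\Lambda).
\]
For $\ang\alpha\leq n_0+3$, the chain rule and \eqref{A1} give $\|\Gamma^\alpha\cE\|_{L^\infty}\lea\tau^{-1}$. This proves (a).

By \eqref{A4}, $\pa_\eta a\in\cO(\e_1\min(n^s,\tau)\Lambda^\nu)$. Since $\min(n^s,\tau)\leq n\Lambda^{s-1}$ and $s-1+\nu\leq1-\nu$, we get
\[
Sa,\ \pa_\eta a\in\cO(\e_1n\Lambda^{1-\nu})\cap\cO(\e_1\tau\Lambda^\nu).
\]
The functions $V^y$, $V^\theta$ and $\tau V^\eta$ are of type $\cF$. The functions $V^\omega$ and $V^p$ have the form $\cF+\cF Sa+\cF\pa_\eta a$. Moreover, $V_0$ is at most quadratic in the potentials. Lemma \ref{lemprod} now gives (b) and (d).

Finally, $dv=v^0(\tau\gamma)^{-1}dv_\perp dz$ at fixed $(t,x)$. Hence
\[
\tau\int\psi f\,dv=\cM\Big[\int\psi\,\frac{v^0}\gamma\,g\,dp\Big],\qquad\psi\,\frac{v^0}\gamma=c+\tau^{-1}\cF .
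\]
Also $(E,B-e_3)=\tau^{-1}\cF$. For the current, $\gamma^{-1}\cL_\eta(v^0,v)=(1,\sv,0)+\tau^{-1}\cF$. This proves (c). \hfill$\Box$

\section{Local theory: proof of Proposition \ref{proplocal}}\label{applocal}

{\it A time function}.
Let $\chi$ be an even Gevrey-$s_0$ cutoff that is nonincreasing on $[0,\infty)$ and equals $1$ on $|\zeta|\leq\sinh(\eta_0+1)$. Let
\[
\Phi(\zeta)=1+\int_0^\zeta\chi(\zeta')\frac{\zeta'\,d\zeta'}{(1+\zeta'^2)^{1/2}} .
\]
Then $\sup|\Phi'|<1$ and $\inf(\Phi-\zeta\Phi')>0$. Let $\ell(\varrho)\geq\max(\varrho,1)$ be Gevrey-$s_0$, with $0\leq\ell'\leq1$ and $\ell(\varrho)=\varrho$ for $\varrho\geq2$. The relation $t=\varrho\,\Phi(x_3/\ell(\varrho))$ defines a function $\varrho\approx t$ on $\{t\geq0\}$ with uniformly spacelike level sets. We have $\varrho=\tau$ when $\varrho\geq2$ and $|\eta|\leq\eta_0+1$. Existence up to the time $\tau_*$ means existence for $\varrho<\tau_*$. This region contains the backward light cones of its points.

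In the variables $(\varrho,x,v)$, Maxwell's evolution equations form a linear symmetrizable hyperbolic system with Gevrey-$s_0$ coefficients. The Vlasov equation is a transport equation whose coefficients are affine in $(E,B)$. The usual energy method \cite{Kato,Wol} gives a unique local smooth solution. It continues as long as its $H^6$ norm and its momentum support stay bounded. On a given interval it exists for small $\e$, has size $O(\e)$ in $H^6$, and has trajectories $O(\e)$-close to the free ones.

\smallskip
{\it Gevrey regularity}.
Let $\mathsf E_k(\varrho)$ be the largest $H^5$ norm of a derivative of order $k$ in $(x,v)$ of $(f,E,B-e_3)$. Suppose that $\mathsf E_0+\mathsf E_1\leq A$ on a compact interval, where $A\geq\e$. We claim that, for $k\geq1$,
\[
\mathsf E_k\leq C_2AN_k,\qquad N_k=((k-1)!)^{s_0}\big(C_3e^{C_4\varrho}\big)^{k-1}.
\]
We choose $C_2$ and $C_3$ large in terms of the data and the coefficients. If the claim holds up to order $k\geq2$ on some initial interval, then the derivatives of order $1\leq l\leq k$ of the transport coefficients are bounded by $C(1+C_2A)N_l$. We also have
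\[
\sum_{l=1}^k\binom klN_lN_{k-l+1}\leq CkN_k,\qquad\int_0^\varrho kN_k\,d\varrho'\leq\frac{2N_k}{C_4}.
\]
So the energy inequality improves the bound on $\mathsf E_k$ when $C_4\gg1+C_2A$. This proves the claim. The equations express $\pa_\varrho$ of the unknowns through their first derivatives in $(x,v)$. An induction on the number of derivatives in $\varrho$ then gives Gevrey-$s_0$ bounds in all variables.

\smallskip
{\it The potentials}.
Let $t-|x|>R$. The sphere of radius $t$ about $x$ encloses the ball $\{|x'|\leq R\}$. On this sphere the Cauchy data of the wave equations for $(E,B-e_3)$ vanish, except for $E_0$. The components of $E_0$ are harmonic outside the ball and are $O(|x'|^{-2})$. Their means over such spheres have the form $c_1+c_2/t$, and so they vanish. By Kirchhoff's formula,
\[
E=-\nabla_x\phi-\pa_tA,\qquad B=e_3+\curl A\qquad\text{for }t-|x|>R .
\]
This region contains $\cB_\tau$ for $\tau\geq\tau_0/2$, and the potentials are Gevrey-$s_0$ there.

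\smallskip
{\it Conclusion}.
Gevrey classes are stable under products and composition. So, on a compact interval of $\tau$, each $u\in\{f,g,b,Sa\}$ satisfies $\|\Gamma^\alpha u\|_{L^\infty}\leq AC^n(n!)^{s_0}$, with $C$ depending on the interval and on an upper bound for $A$. On $[\tau_0/2,\tau_1]$ we have $A=O(\e)$. Since $s>s_0$, the stated bounds follow if $K$ is large in terms of $\tau_1$. The statement on the support follows by comparison with the free flow.

Suppose now that the a priori assumptions hold on $[\tau_0,\tau_*)$. They bound the support of $f$, and all its derivatives in the original variables. The linear energy estimate then bounds all Sobolev norms of $(E,B-e_3)$. So the solution continues beyond $\tau_*$, and it remains Gevrey-$s_0$. In \eqref{A1}--\eqref{A4}, the quotient of the two sides is continuous in $\tau$ for each $\alpha$. It tends to zero as $n\to\infty$, locally uniformly in $\tau$, because $s>s_0$. The assumptions therefore persist on a longer interval. \hfill$\Box$

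\end{document}
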